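# Bott–Chern refinements of Chern and Baum–Bott currents, and a counterexample to the Baum–Bott rationality conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kaufmann, Lärkäng and Wulcan represented the de Rham characteristic classes of torsion sheaves, and Baum–Bott residues, by currents supported on the singular set. For torsion sheaves on an arbitrary complex manifold, we replace their currents by currents of pure bidegree and order zero. These have integral classes for integral polynomials, and are canonical up to $dd^c$ of a current supported on the singular set. For foliations of codimension $q$ we obtain representatives of pure bidegree, and rationality, in all degrees above $3q$. In low degrees both refinements fail. In particular, the Baum–Bott rationality conjecture is false in every codimension $q\ge2$.

## 1. Introduction

Throughout, $M$ is a connected complex manifold of dimension $n$, not assumed compact or Kähler. Let $\mathcal G$ be a coherent sheaf of generic rank $r$, and let $Z$ be the set where $\mathcal G$ is not locally free. If $r=0$, then $Z=\operatorname{supp}\mathcal G$.

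Let $\Phi$ be a polynomial in $e_1,e_2,\dots$, where $\deg e_j=j$, homogeneous of degree $1\le\ell\le n$. We evaluate it on Chern classes or Chern forms, and call it integral, rational or real according to its coefficients. A foliation $\mathcal F$ of codimension $q$ is an involutive coherent subsheaf $T\mathcal F\subset TM$ whose quotient $N\mathcal F$ has rank $q$.

### Known results

Extending [LW, KLW1], Kaufmann, Lärkäng and Wulcan [KLW, Theorems 1.1, 1.2 and 8.2] treat two situations:

- **(S)** $r=0$;
- **(F)** $\mathcal G=N\mathcal F$ and $\ell>q$.

They construct a closed current $R^\Phi$, supported in $Z$, that represents the de Rham class $\Phi(\mathcal G)$. It is unique up to $dN$ with $\operatorname{supp}N\subset Z$. We always take their auxiliary connections to be of type $(1,0)$. In case (S), if $Z$ has pure codimension $p$, then
$$R^{e_p}=(-1)^{p-1}(p-1)!\,[\mathcal G],\qquad R^\Phi=0\ \text{ for all other monomials of degree}\le p, \tag{1.1}$$
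where $[\mathcal G]$ is the fundamental cycle. In case (F), the part of $R^\Phi$ on a compact connected component $Z'$ of $Z$ represents the Baum–Bott residue $\operatorname{res}^\Phi(\mathcal F;Z')\in H_{2n-2\ell}(Z',\mathbb C)$. See also Han [Ha] for case (S).

The current $R^\Phi$ is a sum of currents of bidegrees $(\ell+j,\ell-j)$, and it is not shown to be real or of order zero. The authors remark that their methods do not seem to reach finer theories such as Bott–Chern cohomology.

For *compact* $M$, Wu [Wu, Proposition 1] proved that the Bott–Chern character of $\mathcal G$ has a normal representative supported in $\operatorname{supp}\mathcal G$. That statement includes no uniqueness, integrality, or comparison with $R^\Phi$. For *projective* $M$ there are localized classes in Chow groups [Fu, Chapter 18]. Barbassa [Ba] used them to represent Baum–Bott residues by algebraic cycles when $q=1$ or $\Phi\in(e_{q+1},e_{q+2},\dots)$.

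The *rationality conjecture* of Baum and Bott [BB] states that $\operatorname{res}^\Phi(\mathcal F;Z')$ is rational if $\mathcal F$ is saturated, $\Phi$ is rational and $\ell>q+1$. Special cases are proved in [Su, BS] and, most recently, by Corrêa and Seade [CS].

### New results

Following [AESWY], a *generalized cycle* is a locally finite sum of currents $f_*\alpha$. Here $f:Y\to M$ is a proper holomorphic map from a manifold, and $\alpha$ is an integral polynomial in Chern forms of Hermitian holomorphic bundles on $Y$.

**Theorem A.** *Let $\Phi\in(e_{r+1},e_{r+2},\dots)$; this is no restriction if $r=0$. There is an explicit current $T^\Phi$, linear in $\Phi$, with the following properties.*

1. *It is closed, of bidegree $(\ell,\ell)$, of order zero, and supported in $Z$. If $\Phi$ is integral, it is a generalized cycle, and its class in $H^{2\ell}(M,M\setminus Z)$ is integral.*
2. *Changing the choices in the construction changes $T^\Phi$ by $dd^cS$, where $S$ has order zero and is supported in $Z$.*
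3. *If $M$ is compact, $T^\Phi$ represents the Bott–Chern class $\Phi_{BC}(\mathcal G)$ of [BSW].*
4. *In cases (S) and (F), $R^\Phi=T^\Phi+dN$ with $\operatorname{supp}N\subset Z$. In case (S), the formulas (1.1) hold for $T^\Phi$.*

Let $\mathfrak a_q$ be the ideal generated by $e_{q+1},e_{q+2},\dots$ and by all products of two monomials each of degree $>q$. It contains $e_1^\ell$ for $\ell\ge2q+2$.

It also contains **every** $\Phi$ of degree $\ell>3q$. Indeed, in a monomial in $e_1,\dots,e_q$, collect factors until their degree first exceeds $q$. That degree is at most $2q$, so the remaining factors have degree $>q$.

**Theorem B.** *Let $\mathcal G=N\mathcal F$ and $\Phi\in\mathfrak a_q$. There is a closed $(\ell,\ell)$-current $T^\Phi$, supported in $Z$, such that $R^\Phi=T^\Phi+dN$ with $\operatorname{supp}N\subset Z$. It is real if $\Phi$ is real, and it represents $\Phi_{BC}(N\mathcal F)$ if $M$ is compact. If $\Phi$ is rational, so is the class of $T^\Phi$ in $H^{2\ell}(M,M\setminus Z)$. In particular, the rationality conjecture holds for $\ell>3q$.*

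Some restriction on $\Phi$ is necessary for both the Bott–Chern statement and rationality.

**Theorem C.**

1. *For every $q\ge1$ there is a compact complex manifold with a regular foliation of codimension $q$ such that $c_1(N\mathcal F)^{q+1}\ne0$ in Bott–Chern cohomology. Since $Z=\emptyset$, this class has no representative supported in $Z$.*
2. *Let $q+2\le\ell\le\min(2q,n)$. There is a saturated foliation of codimension $q$ on a projective $n$-fold, and a connected component $A$ of its singular set, such that $\operatorname{res}^{e_1^\ell}(\mathcal F;A)$ is not real. For $q=2$ and $\ell=n=4$, the residue in our example is $-40-30i$.*
3. *Every number field $K\subset\mathbb C$ of degree $q\ge2$ is generated by a residue $\operatorname{res}^{e_1^{q+2}}(\mathcal F;A)$ of a saturated foliation of codimension $q$ on a projective $(q+2)$-fold.*

Thus the rationality conjecture is false, also in the version of [CS] that requires $\ell<n$. For $\Phi=e_1^\ell$, Theorems B and C decide it in every degree except $\ell=2q+1$. We do not decide rationality for $\Phi\notin\mathfrak a_q$ with $2q<\ell\le3q$, and we do not claim order zero in Theorem B.

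**Sources of the ideas.** Reduction to bundles on divisors is used by Grivaux [Gr] and Wu [Wu]. Diagonalizing a complex by blowing up appears in Hu–Li [HL]. Our product with divisors is in the spirit of [AESWY], and integrality follows the pattern of Riemann–Roch without denominators [Fu, §15.3]. Proposition 5.1 is a version of the comparison with Nash residues due to Sertöz [Se] and Brasselet–Suwa [BS]. Asuke's rigid but nontrivial secondary classes [As] motivated Theorem C(2).

## 2. Conventions and quoted results

We put $dd^c=\frac{i}{2\pi}\partial\bar\partial$. We use resolution of singularities and principalization of ideals for complex spaces [Wł]. We also use that changing a Hermitian metric changes the Chern forms by $dd^c$ of smooth forms [BC].

**Supports.** For $W\subset X$ closed, write $H_W^*(X)=H^*(X,X\setminus W;\mathbb C)$. Its classes are represented by pairs $(\omega,\eta)$ of forms or currents, with $d\omega=0$ on $X$ and $d\eta=\omega$ on $X\setminus W$, modulo pairs $(d\alpha,\alpha+d\beta)$. A closed current $T$ supported in $W$ has the class $[T]=[(T,0)]$.

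If $W$ is analytic, the complex of currents supported in $W$ computes $H_W^*(X)$, by Poly's theorem [Po]. Thus $[T]=0$ if and only if $T=dN$ with $\operatorname{supp}N\subset W$.

**Two Chern characters.**

*(BC)* On compact manifolds, coherent sheaves have a Chern character in Bott–Chern cohomology [BSW].

*(Top)* On a relatively compact open subset of a complex manifold, a coherent sheaf has a finite resolution by real-analytic bundles. If the sheaf is supported in $W$, this defines its Chern character in $H^*_W$ [AH1, AH2].

More generally, a finite complex of real-analytic bundles that is exact off $W$ has a Chern character in $H_W^*$. It equals the alternating sum of the Chern characters of the homology sheaves. Its image in $H^*_\Sigma$, for a closed neighbourhood $\Sigma$ of $W$, is computed by any connections compatible with the differentials outside $\Sigma$.

Both theories have the following properties, with supports in the case of (Top).

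- **(a)** $\operatorname{ch}$ is additive on exact sequences and agrees with Chern–Weil theory for bundles.
- **(b)** $f^*\operatorname{ch}(\mathcal S)=\sum_k(-1)^k\operatorname{ch}(L_kf^*\mathcal S)$ for holomorphic maps $f$.
- **(c)** If $F$ is a bundle on a smooth hypersurface $\iota:Y\hookrightarrow X$ and $y=c_1(\mathcal O(Y))$, then $\operatorname{ch}(\iota_*F)=\iota_*\big(\operatorname{ch}(F)\frac{1-e^{-y}}{y}\big)$.

Using Newton's identities, we write $\Phi=\widetilde\Phi(\operatorname{ch}_1,\operatorname{ch}_2,\dots)$. This defines $\Phi_{BC}$.

**Basic connections.** A connection on $N\mathcal F|_{M\setminus Z}$ is *basic* if it has type $(1,0)$ and $\nabla_u\operatorname{pr}(v)=\operatorname{pr}[u,v]$ for $u\in T\mathcal F$ and $v\in TM$. Here $\operatorname{pr}:TM\to N\mathcal F$ is the projection. Equivalently, where $\mathcal F$ is given by $dy_1=\dots=dy_q=0$, the connection matrix in the frame $\partial/\partial y_j$ has entries in the span of the $dy_j$. For such a connection, $\Phi(\nabla)=0$ if $\ell>q$ [BB].

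**The class of $R^\Phi$.** We need the following consequence of [KLW].

**(K)** *Let $M'\Subset M$ be open, let $\Sigma$ be a closed neighbourhood of $Z$, and let $E_\bullet$ be a real-analytic resolution of $\mathcal G$ on $M'$. Let $\nabla^E$ be connections that, outside $\Sigma$, are compatible with the differentials and in case (F) induce a basic connection. Then $\Phi(\nabla^E)$ vanishes outside $\Sigma$ and has the same class as $R^\Phi$ in $H^{2\ell}_\Sigma(M')$.*

For the smooth forms whose limit is $R^\Phi$, this is [KLW, Lemmas 7.1 and 7.3, Example 6.7]. It passes to the limit because, by Poincaré duality, the class is determined by its values on test forms whose differential is supported outside $\Sigma$.

## 3. The construction

In Sections 3 and 4, $\mathcal G$ and $\Phi$ are arbitrary.

### 3.1. Canonical divisors and bundles

Take a local free resolution $(E_\bullet,\varphi_\bullet)$ of $\mathcal G$, and let $\rho_k$ be the generic rank of $\varphi_k:E_k\to E_{k-1}$. For $k\ge1$ and $j\ge0$, let $J_{k,j}$ be the ideal of minors of $\varphi_k$ of size $\rho_k-j$. It is the unit ideal if $j\ge\rho_k$.

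At each stalk, a free resolution is the direct sum of the minimal one and trivial complexes. Adding a trivial complex does not change $J_{k,j}$, so these ideals are globally defined. They are trivial off $Z$, and locally all but finitely many are trivial.

Call a proper modification $\pi:X\to M$ *admissible* if $X$ is smooth, $\pi$ is an isomorphism over $M\setminus Z$, and all $J_{k,j}\mathcal O_X$ are invertible. One exists, by principalizing the product of these ideals. Any two are dominated by a third. Fix one and put $W=\pi^{-1}(Z)$.

**Lemma 3.1.** *Locally on $X$, the complex $\pi^*E_\bullet$ is the direct sum of $\mathcal O^r$ in degree $0$ and of complexes $\mathcal O\xrightarrow{g_{k,i}}\mathcal O$ in degrees $k+1,k$. Here $k\ge0$, $1\le i\le\rho_{k+1}$, $g_{k,i}\not\equiv0$, and $g_{k,i+1}$ divides $g_{k,i}$.*

*Proof.* Consider a nonzero matrix over a local domain whose ideals of minors are all principal. One of its entries, say $g$, generates the ideal of entries. Row and column operations bring the matrix to the form $g(1\oplus\varphi')$, and the ideals of minors of $\varphi'$ are again principal. By induction the matrix has a Smith normal form.

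Hence locally $\pi^*E_k=K_k\oplus C_k$, where $K_k=\ker\pi^*\varphi_k$ and $K_0=\pi^*E_0$. Now put each injective map $C_{k+1}\to K_k$ in Smith form. By generic exactness, its matrix is square for $k\ge1$ and has corank $r$ for $k=0$. ∎

Set $g_{k,i}=1$ for $i>\rho_{k+1}$. The product $\prod_{i>j}g_{k,i}$ generates $J_{k+1,j}\mathcal O_X$, so the ideals $(g_{k,i})$ are globally defined.

Let $\mathcal H_k$ be the torsion subsheaf of $L_k\pi^*\mathcal G$. Locally $\mathcal H_k\cong\bigoplus_i\mathcal O/(g_{k,i})$. For $k\geq1$ it is all of $L_k\pi^*\mathcal G$, and $Q=\pi^*\mathcal G/\mathcal H_0$ is a bundle of rank $r$. For $a=(k,i)$ put
$$D_a=\operatorname{div}(g_{k,i}/g_{k,i+1}),\qquad \mathcal V_a=g_{k,i+1}\mathcal H_k/g_{k,i}\mathcal H_k,\qquad \varepsilon_a=(-1)^k .$$

The $D_a$ form a locally finite family of effective divisors supported in $W$. By the local form, $\mathcal V_a$ is a locally free $\mathcal O_{D_a}$-module of rank $i$. Let $V_a$ be the corresponding vector bundle on the support $|D_a|$. The $\mathcal V_{k,i}$ are the graded pieces of a locally finite filtration of $\mathcal H_k$.

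The local form also shows that if $\tau:X_1\to X$ is a modification with $\pi\tau$ admissible, then the data on $X_1$ are $\tau^*Q$, $\tau^*D_a$ and $\tau^*\mathcal V_a$.

### 3.2. Products with divisors

Call a current on $X$ *elementary* if it is a locally finite sum of currents $f_*\alpha$. Here $f:Y\to X$ is proper and holomorphic, $Y$ is a connected manifold, and $\alpha$ is a sum of closed smooth $(j,j)$-forms.

Let $D$ be an effective divisor with canonical section $s$. Fix a metric on $\mathcal O(D)$, with Chern form $\omega_D$. For elementary $\mu$ put
$$D\cdot\mu=\lim_{\epsilon\to0}\big(\omega_D+dd^c\log(|s|^2+\epsilon)\big)\wedge\mu. \tag{3.1}$$
By the Poincaré–Lelong formula the limit exists, and
$$D\cdot f_*\alpha=\begin{cases}f_*(f^*\omega_D\wedge\alpha),& f(Y)\subset|D|,\\ f_*([f^*D]\wedge\alpha),&\text{otherwise.}\end{cases} \tag{3.2}$$

Resolving the components of $f^*D$ shows that this current is elementary, and can be written using maps into $f(Y)\cap|D|$. In particular $D\cdot D\cdot\mu=\omega_D\wedge(D\cdot\mu)$. By (3.1), the operation commutes with multiplication by smooth forms.

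### 3.3. The current

Choose Hermitian metrics on $Q$, on each $\mathcal O(D_a)$ and on each $V_a$. In a local frame, the metric on $V_a$ is the restriction of a smooth positive matrix on an open subset of $X$. Patch the Chern forms of these matrices with a partition of unity. This gives smooth forms $\hat c_j(V_a)$ on $X$ whose pull-backs under any holomorphic $f:Y\to|D_a|$ are the Chern forms of $f^*V_a$.

Introduce formal variables $c_j(Q)$, $c_j(V_a)$ and $d_a$, with $\deg d_a=1$. Let $v_{a,m}$ be the formal Chern roots of $V_a$. Put
$$c=c(Q)\prod_a\prod_m\Big(\frac{1+v_{a,m}}{1+v_{a,m}-d_a}\Big)^{\varepsilon_a},\qquad P^\Phi=\Phi(c)-\Phi(c(Q)). \tag{3.3}$$

Setting $d_a=0$ removes the factor with index $a$. Hence every monomial of $P^\Phi$ contains some $d_a$, and it contains $d_a$ whenever it contains some $c_j(V_a)$. The coefficients are integers if $\Phi$ is integral.

Order the indices $a$ lexicographically. Write a monomial as $\beta\,d_{a_s}\cdots d_{a_1}$, where $a_1\le\dots\le a_s$ and $\beta$ is a monomial in the Chern variables. Let $\hat\beta$ be the corresponding product of forms, and define
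$$\operatorname{ev}(\beta\,d_{a_s}\cdots d_{a_1})=\hat\beta\wedge\big(D_{a_s}\cdots D_{a_1}\cdot[X]\big),\qquad C^\Phi=\pi_*\operatorname{ev}(P^\Phi). \tag{3.4}$$
Each term is supported in $\bigcap_j|D_{a_j}|$, so the sum is locally finite.

**Proposition 3.2.** *The current $C^\Phi$ has properties (1) and (2) of Theorem A.*

*Proof.* By (3.2), $\operatorname{ev}(P^\Phi)$ is a locally finite sum $\sum f_*\alpha_f$. Each $f:Y\to X$ has image in $W$, and $\alpha_f$ is a polynomial in the Chern forms of the pull-backs of $Q$, of the $\mathcal O(D_a)$, and of those $V_a$ with $f(Y)\subset|D_a|$. The maps and the polynomials do not depend on the metrics. The polynomials are integral if $\Phi$ is.

This proves (1), since proper push-forward preserves integral Borel–Moore classes. A change of metrics changes each $\alpha_f$ by $dd^c\gamma_f$ with $\gamma_f$ smooth. It therefore changes $C^\Phi$ by $dd^c\sum(\pi f)_*\gamma_f$, as required.

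Finally, pass to a higher admissible model $\tau:X_1\to X$, with the pulled-back metrics. By (3.1), each term of (3.4) is an iterated limit of smooth forms, and the forms on $X_1$ are the pull-backs of those on $X$. Since $\tau_*\tau^*$ is the identity on smooth forms, $C^\Phi$ is unchanged. Any two admissible models are dominated by a third, so (2) follows. ∎

## 4. The class of the current

We work in either of two settings: (BC) with $M$ compact, or (Top) over an open set $M'\Subset M$. In the second setting all spaces are tacitly restricted over $M'$. In both, the sums below are finite.

**Lemma 4.1.** *Let $\mathcal V$ be a locally free module on an effective divisor $D\subset X$, and let $V$ be the associated Hermitian bundle on $|D|$. Form $\widehat{\operatorname{ch}}(V)$ from the $\hat c_j(V)$ and put*
$$\Gamma=\widehat{\operatorname{ch}}(V)\wedge\frac{1-e^{-\omega_D}}{\omega_D}.$$
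*Let $f:Y\to X$ be a proper holomorphic map from a connected manifold. Then $f^*\operatorname{ch}(\mathcal V)$ is represented by $f^*(\omega_D\wedge\Gamma)$ if $f(Y)\subset|D|$, and by $[f^*D]\wedge f^*\Gamma$ otherwise. In (Top) this holds with supports in $f^{-1}|D|$.*

*Proof.* Locally $\mathcal V$ is the cokernel of $s\cdot\mathrm{Id}$. If $f(Y)\subset|D|$, its only derived pull-backs are
$$L_0f^*\mathcal V=f^*V,\qquad L_1f^*\mathcal V=f^*V\otimes f^*\mathcal O(-D).$$
The claim follows from (a) and (b).

Otherwise the higher derived pull-backs vanish, and $f^*\mathcal V$ is locally free on $f^*D$. So we may assume $Y=X$. By (b) and the projection formula, we may also pass to a modification. Thus we assume $D=Y_1+\dots+Y_N$, where the $Y_j$ are smooth and any two are equal or transverse.

Choose metrics on the $\mathcal O(Y_j)$, equal for equal $Y_j$, with Chern forms $\omega_j$ and canonical sections $s_j$. We may give $\mathcal O(D)$ the product metric, since this does not change the class of $[D]\wedge\Gamma$.

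The sheaf $\mathcal V$ has a filtration with quotients $V|_{Y_j}\otimes\mathcal O(-Y_1-\dots-Y_{j-1})$. By (a) and (c), the difference between $\operatorname{ch}(\mathcal V)$ and the class of $[D]\wedge\Gamma$ is represented by
$$\sum_j[Y_j]\wedge\widehat{\operatorname{ch}}(V)\wedge p_j(\omega_1,\dots,\omega_N), \tag{4.1}$$
where, with $y=y_1+\dots+y_N$,
$$p_j=e^{-(y_1+\dots+y_{j-1})}\frac{1-e^{-y_j}}{y_j}-\frac{1-e^{-y}}{y}.$$

Telescoping gives $\sum_jy_jp_j=0$. By exactness of the Koszul complex over $\mathbb Q[[y_1,\dots,y_N]]$, we can write $p_j=\sum_ky_kp_{jk}$ with $p_{jk}=-p_{kj}$. So (4.1) equals
$$\sum_{j<k}\widehat{\operatorname{ch}}(V)\wedge p_{jk}(\omega)\wedge\big(\omega_k\wedge[Y_j]-\omega_j\wedge[Y_k]\big).$$
The last factor is zero if $Y_j=Y_k$. Otherwise it equals
$$dd^c\big(\log|s_j|^2\,[Y_k]-\log|s_k|^2\,[Y_j]\big).$$
The other factors pull back to closed forms on $Y_j$ and $Y_k$. Hence (4.1) is $dd^c$ of a current supported in $|D|$. ∎

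Put
$$\kappa=\sum_a\varepsilon_a\operatorname{ch}(\mathcal V_a)=\sum_k(-1)^k\operatorname{ch}(\mathcal H_k).$$

**Proposition 4.2.** *The current $\operatorname{ev}(P^\Phi)$ represents $\widetilde\Phi(\operatorname{ch}Q+\kappa)-\widetilde\Phi(\operatorname{ch}Q)$. In (Top) this holds with supports in $W$, which makes sense because every term contains a component of $\kappa$.*

*Proof.* The Chern character corresponding to $c$ in (3.3) is
$$\operatorname{ch}Q+\sum_a\varepsilon_a\gamma_a,\qquad \gamma_a=\operatorname{ch}(V_a)(1-e^{-d_a}).$$
Let $\gamma_{a,j}$ be the part of $\gamma_a$ of degree $j$. Expanding $\widetilde\Phi$ writes $P^\Phi$ as a linear combination of products
$$\beta(Q)\,\gamma_{a_s,j_s}\cdots\gamma_{a_1,j_1},\qquad s\ge1,\quad a_1\le\dots\le a_s.$$

Let $\Gamma_{a,j-1}$ be the $(j-1,j-1)$-component of the form $\Gamma$ attached to $\mathcal V_a$. By §3.2, $\operatorname{ev}$ of the product above is obtained from $[X]$ by applying successively the operators
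$$\mu\longmapsto\Gamma_{a,j-1}\wedge(D_a\cdot\mu),\qquad (a,j)=(a_1,j_1),\dots,(a_s,j_s),$$
and then multiplying by $\hat\beta(Q)$.

By Lemma 4.1, the first step gives a representative of $\operatorname{ch}_{j_1}(\mathcal V_{a_1})$ with supports in $W$. It is a sum of terms $f_*\alpha$ with $f(Y)\subset W$. By (3.2), Lemma 4.1 on each $Y$, and the projection formula, every later step multiplies the class by $\operatorname{ch}_j(\mathcal V_a)$. Summing the products proves the claim. ∎

If $M$ is compact, (a) and (b) give $\pi^*\operatorname{ch}(\mathcal G)=\operatorname{ch}Q+\kappa$. Let $\nabla^Q$ be the Chern connection of $Q$. Since $\pi_*\pi^*=\mathrm{id}$, we conclude that
$$\pi_*\Phi(\nabla^Q)+C^\Phi\quad\text{represents}\quad\Phi_{BC}(\mathcal G). \tag{4.2}$$

## 5. Proofs of Theorems A and B

In case (F), fix a basic connection $\nabla^B$ on $Q|_{X\setminus W}=N\mathcal F|_{M\setminus Z}$. For a connection $\nabla$ on $Q$, let $\eta^\Phi$ be the Chern–Simons form of the segment from $\nabla^B$ to $\nabla$. Then $d\eta^\Phi=\Phi(\nabla)$ on $X\setminus W$. The class
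$$\nu^\Phi=[(\Phi(\nabla),\eta^\Phi)]\in H^{2\ell}_W(X)$$
is independent of $\nabla$, by the usual transgression formula. It vanishes for $\Phi\in(e_{q+1},e_{q+2},\dots)$, because $Q$ has rank $q$. In case (S) we have $Q=0$, and we put $\nu^\Phi=0$.

**Proposition 5.1.** *In cases (S) and (F), $[R^\Phi]=\pi_*\nu^\Phi+[C^\Phi]$ in $H_Z^{2\ell}(M)$.*

*Proof.* A relative singular cycle is compact, and its boundary avoids a neighbourhood of $Z$. So it suffices to prove the equality in $H^{2\ell}_\Sigma(M')$ for all $M'$ and $\Sigma$ as in (K).

Take $E_\bullet$ and $\nabla^E$ as in (K), inducing $\nabla^B$ outside $\Sigma$ in case (F). Take $\nabla$ equal to $\nabla^B$ outside $\pi^{-1}\Sigma$. Then $\Phi(\nabla)$ represents the image of $\nu^\Phi$.

The complex $\pi^*E_\bullet\to Q\to0$ is exact off $W$. By flatness, its homology sheaves are the $\mathcal H_k$ tensored with the real-analytic functions. Our connections are compatible with it outside $\pi^{-1}\Sigma$. Hence the form
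$$\hat\kappa=\operatorname{ch}(\pi^*\nabla^E)-\operatorname{ch}(\nabla)$$
represents $\kappa$ with supports in $\pi^{-1}\Sigma$. At the level of forms,
$$\pi^*\Phi(\nabla^E)=\Phi(\nabla)+\big(\widetilde\Phi(\operatorname{ch}(\nabla)+\hat\kappa)-\widetilde\Phi(\operatorname{ch}(\nabla))\big).$$
Apply $\pi_*$, and use (K) and Proposition 4.2. ∎

**Proof of Theorem A.** Put $T^\Phi=C^\Phi$. Parts (1) and (2) are Proposition 3.2. Since $Q$ has rank $r$, we have $\Phi(\nabla^Q)=0$, so (3) follows from (4.2). Since $\nu^\Phi=0$, Proposition 5.1 and Poly's theorem give $R^\Phi=T^\Phi+dN$.

Suppose $r=0$ and $Z$ has pure codimension $p$. By the support theorems for closed currents of order zero [De, III.2], $T^\Phi=0$ for $\ell<p$. For $\ell=p$, they show that $T^\Phi=\sum m_j[Z_j]$, where the $Z_j$ are the irreducible components of $Z$. The $m_j$ are determined by the class in $H^{2p}_Z(M)$. So (1.1) transfers to $T^\Phi$. ∎

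**Proof of Theorem B.** The ideal $\mathfrak a_q$ is generated by monomials. By linearity and Theorem A, we may assume $\Phi=\Phi_1\Phi_2$, with $\Phi_j$ a monomial of degree $\ell_j>q$. We choose $\pi$ so that $W$ is a normal crossing divisor.

*Step 1: a basic connection with poles.* Near a point of $X$, choose a holomorphic frame $u_1,\dots,u_n$ of $\pi^*TM$ such that $u_{q+1},\dots,u_n$ span the kernel of $\pi^*TM\to Q$. The $u_j$ are meromorphic vector fields on $X$ with poles in $W$. With $u^i$ the dual coframe, the formula
$$\nabla\operatorname{pr}(u_j)=\sum_{i>q}u^i\otimes\operatorname{pr}[u_i,u_j]\qquad(j\le q)$$
defines a basic connection off $W$ that is meromorphic along $W$.

Patch these connections with a partition of unity on $X$ to get $\nabla^B$. Its local matrices are smooth forms divided by powers of a local equation $g$ of $W$.

*Step 2: rationality.* Take $\nabla=\nabla^Q$, and put $\omega_j=\Phi_j(\nabla^Q)$ and $\eta_j=\eta^{\Phi_j}$.

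Let $\Omega_j$ be the form $\Phi_j$ of the interpolating connection on $(X\setminus W)\times[0,1]$. It vanishes at $t=0$. So $\Omega_1=dH$, where $H|_{t=0}=0$ and $H|_{t=1}=\eta_1$. Integrating $\Omega_1\wedge\Omega_2=d(H\wedge\Omega_2)$ over $[0,1]$ shows that $\eta^\Phi-\eta_1\wedge\omega_2$ is exact. Thus
$$\nu^\Phi=[(\omega_1\wedge\omega_2,\ \eta_1\wedge\omega_2)]=\nu^{\Phi_1}\smile\Phi_2(Q). \tag{5.1}$$

The rational class $\Phi_2(Q)$ vanishes on $X\setminus W$, so it lifts to a rational class $u\in H^{2\ell_2}_W(X)$. In a product of two classes supported in $W$, one may forget the support of either factor. Therefore
$$\nu^\Phi=\nu^{\Phi_1}\smile u=\Phi_1(Q)\smile u,$$
which is rational. By Propositions 3.2 and 5.1, $[R^\Phi]$ is rational.

*Step 3: pure bidegree.* Both connections have type $(1,0)$, so every component of $\eta_j$ has holomorphic degree at least $\ell_j$. The forms $\omega_j$ are real, of bidegree $(\ell_j,\ell_j)$. Put $\sigma=\eta_1\wedge\overline{\eta_2}$. Then
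$$d\sigma=\omega_1\wedge\overline{\eta_2}-\eta_1\wedge\omega_2.$$
The first term has holomorphic degree at most $\ell-1$, and the second at least $\ell$.

Let $\gamma$ be the $(\ell-1,\ell-1)$-component of $\sigma$, and let $\sigma'$ be the part of $\sigma$ of holomorphic degree $\ge\ell$. Comparing the parts of holomorphic degree $\ge\ell$ gives
$$\eta_1\wedge\omega_2=-\partial\gamma-d\sigma'\qquad\text{on }X\setminus W. \tag{5.2}$$

By Step 1, $\gamma$ is locally a smooth form times $|g|^{-2N}$, with $g$ a monomial in local coordinates. Taking finite parts and using a partition of unity, extend it to an $(\ell-1,\ell-1)$-current $\tilde\gamma$ on $X$. Put
$$S=\omega_1\wedge\omega_2+\bar\partial\partial\tilde\gamma.$$

By (5.1) and (5.2), $S$ is a closed $(\ell,\ell)$-current supported in $W$, and $[S]=\nu^\Phi$. This class is real, so the same holds for $\operatorname{Re}S$. Moreover, $\operatorname{Re}S-\Phi(\nabla^Q)$ is $dd^c$-exact. By Proposition 5.1, Poly's theorem and (4.2), the current
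$$T^\Phi=\pi_*\operatorname{Re}S+C^\Phi$$
has all the required properties. ∎

## 6. Proof of Theorem C(1)

We use a complex structure of Loeb–Nicolau type [LN]. Let $u=x+iy\in\mathbb C$ act on $(\mathbb C^2\setminus0)\times(\mathbb C^2\setminus0)$ by
$$u\cdot(z_1,z_2,w)=\big(e^{2(i+1)u}z_1,\ e^{(i-1)u}z_2,\ e^uw\big).$$
Choose a smooth convex function $F$ with $F(t)=0$ for $t\ll0$ and $F(t)=t$ for $t\gg0$. Put
$$\rho=\log|w|^2,\qquad \phi_1=\log|z_1|-\rho,\qquad\phi_2=\log|z_2|^2+\rho,$$
$$\tau=\phi_1-\phi_2,\qquad\phi=\phi_2+F(\tau).$$

The function $\phi$ is smooth everywhere, and $\tau$ is invariant. The action translates $(\rho,\phi)$ by $(2x,-2y)$. So it is free and proper, and the quotient $M\cong\{\rho=\phi=0\}$ is a compact complex threefold.

The form $(i-1)z_2\,dz_1-2(i+1)z_1\,dz_2$ is integrable, nowhere zero, and vanishes on the orbits. The action multiplies it by $e^{(1+3i)u}$. It therefore defines a regular foliation $\mathcal F$ of codimension one on $M$, and $e^{-(\rho+3\phi)}$ is a metric on $N\mathcal F$.

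The forms
$$\alpha=\bar\partial\partial\rho,\qquad\beta=\bar\partial\partial\phi,\qquad\eta=\partial\phi-i\partial\rho$$
are invariant and annihilate the orbit directions, so they descend to $M$. The curvature of $N\mathcal F$ is $-(\alpha+3\beta)$. The form $\alpha$ is a multiple of the Fubini–Study form pulled back by $[w]:M\to\mathbb P^1$, so $\alpha^2=0$.

Since $\bar\partial\partial\tau=-2\alpha$ where $z_1z_2\ne0$, we have
$$\beta=(1-2F'(\tau))\,\alpha+F''(\tau)\,\bar\partial\tau\wedge\partial\tau.$$
Let $G$ be a primitive of $2F'(1-F')$. It is constant near $\pm\infty$, so $G(\tau)$ is smooth on $M$, and
$$\beta^2=\bar\partial\partial\big(G(\tau)\alpha\big).$$
Also $d\eta=\beta-i\alpha$ and $d\bar\eta=-\beta-i\alpha$. Hence
$$\bar\partial\partial(\eta\wedge\bar\eta)=-d\eta\wedge d\bar\eta=\beta^2.$$
So $\psi=\eta\wedge\bar\eta-G(\tau)\alpha$ is $\partial\bar\partial$-closed.

By Stokes' theorem $\int_M\beta^2\wedge\psi=0$. Therefore
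$$\int_M(\alpha+3\beta)^2\wedge\psi=6\int_MF''(\tau)\,\alpha\wedge\bar\partial\tau\wedge\partial\tau\wedge\eta\wedge\bar\eta.$$
The integrand is a constant multiple of a semipositive form. It is not identically zero, because $\partial\tau$ and $\eta$ are independent on the fibres of $[w]$ where $z_1z_2\ne0$. Thus $c_1(N\mathcal F)^2$ is not $dd^c$-exact.

For general $q$, foliate $M\times\mathbb P^{q-1}$ by the sets $(\text{leaf})\times(\text{point})$. The first Chern class of the normal bundle is $c_1(N\mathcal F)+qh$, where $h$ is the hyperplane class. Its $(q+1)$-st power pairs with $\psi$ to give
$$\binom{q+1}{2}q^{q-1}\int_Mc_1(N\mathcal F)^2\wedge\psi\ne0.\qquad∎$$

## 7. Proof of Theorem C(2) and C(3)

### 7.1. The foliations

Let $A=(\mathbb C/\mathbb Z[i])^g$, with coordinates $w_1,\dots,w_g$. For a complex symmetric matrix $S$ put
$$x_S=\frac i2\sum_{a,b}S_{ab}\,dw_a\wedge d\bar w_b,\qquad\text{so that}\qquad\int_Ax_S^g=g!\det S.$$
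If $S$ has integer entries, $x_S$ is a real form with integral periods. It is then the Chern form of a Hermitian holomorphic line bundle.

Fix integer symmetric matrices $S_1,S_2$ and a number $t\in\mathbb C^*$ such that
$$\operatorname{rank}(S_1-tS_2)\le q-1\le g. \tag{7.1}$$
Let $L_1,L_2$ be Hermitian line bundles with Chern forms $x_j=x_{S_j}=\frac{i}{2\pi}\Theta_j$.

Choose $q-1$ independent constant $(1,0)$-forms whose span contains all the forms $\sum_a(S_1-tS_2)_{ab}\,dw_a$. Let $\beta$ be their wedge product. Then
$$(\Theta_1-t\Theta_2)\wedge\beta=0. \tag{7.2}$$

Let $p:U\to A$ be the total space of $L_1\oplus L_2$, of dimension $n=g+2$, and identify $A$ with the zero section. Let $z_j$ be the tautological section of $p^*L_j$, and let $\nabla$ denote the pulled-back Chern connections. Define a $(q,0)$-form with values in $L=p^*(L_1\otimes L_2)$ by
$$\Omega=(t\,z_1\nabla z_2-z_2\nabla z_1)\wedge\beta.$$
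By (7.2),
$$\nabla\Omega=(1+t)\,\nabla z_1\wedge\nabla z_2\wedge\beta. \tag{7.3}$$
The right side has type $(q+1,0)$, so $\Omega$ is holomorphic. It is decomposable and vanishes exactly on $A$.

Put
$$\alpha_j=\frac{\nabla z_j}{z_j},\qquad |z|^2=|z_1|^2+|z_2|^2,\qquad s_j=\frac{|z_j|^2}{|z|^2},\qquad \sigma=\frac{s_1}{t}\alpha_1+s_2\alpha_2.$$
Then $\sigma$ is a smooth $(1,0)$-form on $U\setminus A$. Since $s_1+s_2=1$, equation (7.3) becomes
$$\nabla\Omega=(1+t)\,\sigma\wedge\Omega. \tag{7.4}$$

By Frobenius' theorem, $\ker\Omega$ is a saturated foliation $\mathcal F$ of codimension $q$, regular off $A$. As $A$ has codimension two, $\Omega$ identifies $\det N\mathcal F$ with $L$. Every point of $A$ is singular. Otherwise $\Omega$ would locally be a nowhere vanishing form times a holomorphic function whose zero set has codimension two.

The coefficients of $\Omega$ are polynomial in the fibre coordinates. Hence $\mathcal F$ extends to a saturated foliation on the projective manifold
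$$M=\mathbb P(\mathcal O\oplus L_1)\times_A\mathbb P(\mathcal O\oplus L_2),$$
and $A$ is a connected component of its singular set.

### 7.2. The residue

**Proposition 7.1.** *For $q<\ell\le n$, the residue $\operatorname{res}^{e_1^\ell}(\mathcal F;A)$ is Poincaré dual in $A$ to*
$$\varrho=(\ell-1)\left(\int_{-1/t}^1(sx_1+x_2)^{\ell-2}\,ds+\int_{-t}^1(x_1+sx_2)^{\ell-2}\,ds\right). \tag{7.5}$$

*Proof.* By (7.4), the $(1,0)$-connection $\nabla'=\nabla-(1+t)\sigma$ on $L|_{U\setminus A}$ satisfies $\nabla'\Omega=0$. In foliated coordinates, this says that its connection form lies in the span of $dy_1,\dots,dy_q$. So $\nabla'$ differs from the determinant of any basic connection by a conormal form $\vartheta$. Adding $\frac1q\vartheta\cdot\mathrm{Id}$ to that basic connection shows that $\nabla'$ is itself the determinant of a basic connection.

By definition [BB], the residue is the class of $e_1(\nabla^E)^\ell$ in $H_c^{2\ell}(U)\cong H_{2n-2\ell}(A)$. Here $\nabla^E$ are connections on a resolution of $N\mathcal F$ which, outside a compact set, are compatible and induce this basic connection.

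The form $e_1(\nabla^E)$ is the Chern form of a connection on $\det N\mathcal F=L$ that equals $\nabla'$ outside a compact set. Any two such connections on $L$ give the same compactly supported class. We may therefore use
$$\nabla^\chi=\nabla-(1+t)\chi\sigma,$$
where $\chi=\chi(|z|^2)$ increases from $0$ near $A$ to $1$ outside a compact set. By the Thom isomorphism, the residue is dual to the fibre integral $p_*\big(c_1(\nabla^\chi)^\ell\big)$.

Put
$$b_1=1-\frac{1+t}{t}\chi s_1,\qquad b_2=1-(1+t)\chi s_2.$$
Where $z_1z_2\neq0$, we have $\nabla^\chi=\nabla+\sum_j(b_j-1)\alpha_j$ and $d\alpha_j=\Theta_j$. Hence
$$c_1(\nabla^\chi)=b_1x_1+b_2x_2+\frac i{2\pi}\big(db_1\wedge\alpha_1+db_2\wedge\alpha_2\big).$$

Only the term containing both $db_1\wedge\alpha_1$ and $db_2\wedge\alpha_2$ contributes to the fibre integral. On a fibre, $\alpha_j=d\log|z_j|+i\,d\arg z_j$, and the $b_j$ depend only on $(|z_1|,|z_2|)$. Integrating over the two angles gives
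$$p_*\big(c_1(\nabla^\chi)^\ell\big)=\ell(\ell-1)\int_{\mathbb R_+^2}(b_1x_1+b_2x_2)^{\ell-2}\,db_1\wedge db_2.$$

The map $(\chi s_1,\chi s_2)$ covers the standard triangle with degree one. So $(b_1,b_2)$ sweeps out the oriented affine triangle in $\mathbb C^2$ with vertices
$$P_0=(1,1),\qquad P_1=(-1/t,1),\qquad P_2=(1,-t).$$

For $f$ a homogeneous polynomial of degree $\ell-2$ in $(b_1,b_2)$,
$$\ell f\,db_1\wedge db_2=d\big(f\,(b_1\,db_2-b_2\,db_1)\big).$$
Apply Stokes' theorem. The edge $P_1P_2$ contributes nothing, since it lies on a complex line through the origin. The edges $P_0P_1$ and $P_2P_0$ give the two integrals in (7.5). ∎

### 7.3. Proof of C(2)

Put $g=n-2$, $m=\ell-2$, $k=\lfloor m/2\rfloor$ and $t=2i$. Let $S_1$ and $S_2$ be block diagonal, beginning with $k$ copies of
$$\begin{pmatrix}0&2\\2&0\end{pmatrix}\qquad\text{and}\qquad\begin{pmatrix}1&0\\0&-1\end{pmatrix}$$
respectively. If $m$ is odd, add the blocks $(1)$ and $(0)$ respectively. Fill the remaining $g-m$ rows and columns with zeros.

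Each $2\times2$ block of $S_1-tS_2$ has rank one. So the total rank is $\lceil m/2\rceil$, which is at most $q-1$ because $\ell\le2q$. Also $q-1\le m\le g$. Thus (7.1) holds.

Let $A'\subset A$ be the product of the first $m$ factors. By (7.5),
$$\int_{A'}\varrho=(-1)^k(m+1)!\left(\int_{i/2}^1(1+4s^2)^ks^{m-2k}\,ds+\int_{-2i}^1(4+s^2)^k\,ds\right).$$
Put $B=\int_0^1(1-y^2)^k\,dy>0$. The imaginary part of the bracket is $(2\cdot4^k-\frac12)B$ for even $m$, and $2\cdot4^kB$ for odd $m$. It is nonzero in both cases, so the residue is not real.

For $q=2$ and $\ell=n=4$, the residue is
$$-6\left(\tfrac{20}{3}+5i\right)=-40-30i.\qquad∎$$

*A check.* In this last example the singular set of $\mathcal F$ on $M$ consists of four sections. Two have residue $-40-30i$. The other two, where $t$ is replaced by $-t$, have residue $-40+30i$. The sum agrees with the Chern number
$$\int_Mc_1(N\mathcal F)^4=16\int_A(x_1^2+x_2^2)=-160.$$

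### 7.4. Proof of C(3)

Put $g=q=[K:\mathbb Q]$ and $\ell=n=g+2$. Let $\theta_1,\dots,\theta_g$ be an integral basis of $K$, with discriminant $\Delta$. For a nonzero $t\in\mathcal O_K$, let $t=t_1,\dots,t_g$ be its images under the embeddings of $K$ in $\mathbb C$. Put
$$S_1=\big(\operatorname{Tr}(t\theta_a\theta_b)\big),\qquad S_2=\big(\operatorname{Tr}(\theta_a\theta_b)\big).$$
Then $\det(uS_1+vS_2)=\Delta\prod_j(ut_j+v)$, so (7.1) holds. By (7.5), the residue is the number $\varrho_1$, where
$$\varrho_k=(g+1)!\,\Delta\left(\int_{-1/t_k}^1\prod_j(st_j+1)\,ds+\int_{-t_k}^1\prod_j(t_j+s)\,ds\right).$$
The integrands have rational coefficients. Hence $\varrho_1\in K$, and its images under the embeddings are $\varrho_1,\dots,\varrho_g$.

For $k\ne l$, regard $\varrho_k-\varrho_l$ as a rational function of independent variables $t_1,\dots,t_g$. It is the sum of a homogeneous part of degree $-1$ and a nonzero multiple of
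$$\int_{-t_k}^{-t_l}\prod_j(t_j+s)\,ds,$$
which is homogeneous of degree $g+1$. This integral is nonzero when the $t_j$ are real and distinct and $t_k,t_l$ are adjacent. So $\varrho_k-\varrho_l$ is not identically zero.

The image of $\mathcal O_K$ is Zariski dense in $\mathbb C^g$. We can therefore choose $t$ so that the $\varrho_k$ are pairwise distinct. Then $\mathbb Q(\varrho_1)=K$. ∎
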